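# Exact minimax rates for Gaussian mixtures with unequal covariances, and an arithmetic phase transition in the weights

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the minimax rate of parameter estimation for mixtures of $k$ Gaussians with unknown means and unequal unknown covariances, for every $k$, in every fixed dimension, and without separation. With unknown weights the rate is $n^{-1/(8k-4)}$. With known weights of least common denominator $D\le\infty$, it is $n^{-1/(4\min\{D,\,2k-1\})}$. The maximum likelihood estimator attains both rates with no logarithmic factor.

## 1. Introduction

### Setting

Fix $d\ge1$ and $k\ge2$. For $\theta=(\mu,\Sigma)$, let $\phi_\theta$ be the $N(\mu,\Sigma)$ density on $\mathbb R^d$. Let $\Theta$ be a compact set of such pairs, with nonempty interior and every $\Sigma$ positive definite.

Let $\mathcal G_k$ be the set of probability measures on $\Theta$ with at most $k$ atoms. For a probability vector $w=(w_1,\dots,w_k)$ with positive entries, let $\mathcal G_w=\{\sum_i w_i\delta_{\theta_i}:\theta_i\in\Theta\}$, where the $\theta_i$ may coincide. We observe $n$ independent draws from $p_G=\int\phi_\theta\,dG(\theta)$.

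Write $W_p$, $1\le p\le\infty$, for the Wasserstein distance based on the metric
$$\rho(\theta,\theta')=|\mu-\mu'|+\|\Sigma-\Sigma'\|_{\rm op}^{1/2}.$$
This is the scaling used in [HP, MH]. Let $W^{\rm loc}$ and $W^{\rm cov}$ be the ordinary 1-Wasserstein distances between the $\mu$-marginals and between the $\Sigma$-marginals. Then $W^{\rm loc}\le W_1$ and $W^{\rm cov}\le W_2^2$. The Euclidean 1-Wasserstein distance lies between $W^{\rm loc}$ and a constant times $W_1$. Put
$$\Delta_r(G,G')=\max_{|\alpha|\le r}\Big|\int x^\alpha(p_G-p_{G'})\,dx\Big|.$$

We write $\hat G$ for a maximum likelihood estimator (MLE) over the class considered. We use only that its likelihood is at least that of the true $G$, so our bounds also cover the MLE over any subclass containing $G$. Positive constants $c,C$ may depend on the class, but not on $n$ or $G$.

### Previous results

* Manole and Ho [MH] treat $k=2$, $d=1$, mean zero and known weights $(\pi,1-\pi)$. They bound the MLE's risk by $(\log n/n)^{1/(2\bar r)}$ and the minimax risk from below by $n^{-1/(2\bar r)}$, where $\bar r$ is defined by a polynomial system. They prove $\bar r=4$ for $\pi=1/2$. For $\pi<1/2$ they prove $\bar r\ge6$, verify equality by computer for 49 values, and conjecture equality in general.
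* Hardt and Price [HP] obtain the rate $n^{-1/12}$ for $k=2$ with weights bounded below, and the lower bound $n^{-1/(6k-2)}$ for general $k$.
* Kalai, Moitra and Valiant [KMV, MV] show that a combination of $N$ univariate Gaussians has at most $2N-2$ sign changes. Hence $4k-2$ moments identify a mixture. They deduce polynomial rates without sharp exponents.
* Wu and Yang [WY] obtain the rate $n^{-1/(4k)}$ for a *common* unknown variance, and Bui [B] extends this to growing dimension. Wu and Yang also observe that scale mixtures require $4k-2$ moments. That example underlies the covariance lower bound in Theorem 2(c), but says nothing about means.
* Ho and Nguyen [HN] and Zhang and Zhang [ZZ] obtain the *pointwise* MLE rate $(\log n/n)^{1/(4(k-k_0+1))}$ at a fixed truth with $k_0<k$ atoms. They need a lower bound on the fitted weights when $k-k_0\ge3$.

The uniform minimax rate is listed as open in [NW, ZZ]. The Manole–Ho conjecture is listed as open in [ZZ].

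### New results

Let $\operatorname{den}(w)$ be the least positive integer $D$ with $Dw\in\mathbb Z^k$, or $\infty$ if there is none.

**Theorem 1 (known weights).** Let $r=2\min\{\operatorname{den}(w),\,2k-1\}$.

(a) For $G,G'\in\mathcal G_w$,
$$W_\infty(G,G')^r\le C\Delta_r(G,G')\le C'\|p_G-p_{G'}\|_1 .$$
Some distinct $G,G'\in\mathcal G_w$ have $\Delta_{r-1}(G,G')=0$.

(b) The MLE satisfies $\sup_{G\in\mathcal G_w}\mathbb E\,W_\infty(\hat G,G)^2\le Cn^{-1/r}$.

(c) Every estimator $\tilde G$ satisfies
$$\sup_{G\in\mathcal G_w}\mathbb E\,W_1(\tilde G,G)\ge cn^{-1/(2r)},\qquad \sup_{G\in\mathcal G_w}\mathbb E\,W^{\rm cov}(\tilde G,G)\ge cn^{-1/r}.$$

Thus equally weighted mixtures are determined by their moments of order at most $2k$, and their rate is $n^{-1/(4k)}$. For $k=3$, the rate is $n^{-1/12}$ for $(\frac13,\frac13,\frac13)$, $n^{-1/16}$ for permutations of $(\frac14,\frac14,\frac12)$, and $n^{-1/20}$ for all other weights. For $k=2$ we obtain the two rates of [MH], for every $\pi$ and without logarithms (Section 7).

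**Theorem 2 (unknown weights).** Let $r=4k-2$.

(a) For $G,G'\in\mathcal G_k$, we have $W_r(G,G')^r\le C\Delta_r(G,G')\le C'\|p_G-p_{G'}\|_1$.

(b) For $1\le p<r$, the MLE satisfies $\sup_{G\in\mathcal G_k}\mathbb E\,W_p(\hat G,G)^p\le C_p\,n^{-p/(2r)}$.

(c) Every estimator $\tilde G$ satisfies
$$\sup_{G\in\mathcal G_k}\mathbb E\,W^{\rm loc}(\tilde G,G)\ge cn^{-1/(2r)},\qquad \sup_{G\in\mathcal G_k}\mathbb E\,W^{\rm cov}(\tilde G,G)\ge cn^{-1/r}.$$

(d) Let $G_0$ have $k_0<k$ atoms, at least one of them interior to $\Theta$. If the suprema are restricted to a sufficiently small fixed $W_1$-ball around $G_0$, then (b) and (c) hold with $r=4(k-k_0)+2$.

So the exact global rates are $n^{-1/(8k-4)}$ for means and $n^{-1/(4k-2)}$ for covariances. The lower bounds rest on the following characterization.

**Theorem 3.** Let $N\ge2$ and let $c_1,\dots,c_N$ be nonzero reals. The following are equivalent.

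1. There are distinct univariate Gaussians such that the moments of $\sum_i c_i\phi_{\theta_i}$ of orders $0,\dots,2N-3$ vanish.
2. There is a tree on $\{1,\dots,N\}$, whose edges join indices with $c_ic_j<0$, and there are edge weights $b_e>0$, such that $|c_i|=\sum_{e\ni i}b_e$ for all $i$.

Our constants come from compactness and are not explicit. For known weights we do not claim a lower bound for the means alone.

## 2. Sign changes

From now on a *measure* is a finite sum $\nu=\sum_{i=1}^Nc_i\delta_{\theta_i}$ with distinct atoms and nonzero real weights. We allow $\Sigma_i$ to be any symmetric matrix. Put
$$q_\theta(t)=\mu^\top t+\tfrac12t^\top\Sigma t,\qquad F_\nu(t)=\sum_ic_ie^{q_{\theta_i}(t)},\qquad m_\alpha(\nu)=\partial^\alpha F_\nu(0).$$
Let $\operatorname{ord}\nu$ be the order of vanishing of $F_\nu$ at $0$. If all $\Sigma_i$ are positive definite, the $m_\alpha(\nu)$ are the moments of $p_\nu=\sum c_i\phi_{\theta_i}$. Distinct functions $e^{q_\theta}$ are linearly independent over the polynomials, as one sees by comparing their growth along a generic real ray.

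The *zoom* of $\nu$ at $\theta_0$ by $s>0$ is its image $\tilde\nu$ under $(\mu,\Sigma)\mapsto((\mu-\mu_0)/s,(\Sigma-\Sigma_0)/s^2)$. Zooming divides $\rho$ by $s$. It preserves the order, because
$$F_\nu(t)=e^{q_{\theta_0}(t)}F_{\tilde\nu}(st).\tag{1}$$

In the rest of this section $d=1$, $\theta=(\mu,v)$, and $\Phi_\theta$ is the distribution function of $\phi_\theta$. Let $S(g)$ be the number of sign changes of $g:\mathbb R\to\mathbb R$, ignoring zeros. We use three classical facts.

* **(S1)** If $g_n\to g$ pointwise, then $S(g)\le\liminf S(g_n)$.
* **(S2)** Convolving a bounded piecewise continuous function with a Gaussian does not increase $S$ [K].
* **(S3)** If a Schwartz function $g\ne0$ has vanishing moments of orders $0,\dots,j-1$, then $S(g)\ge j$. Otherwise $Pg\ge0$ for some nonzero polynomial $P$ of degree less than $j$.

**Lemma 4.** Let all variances be positive.

(a) If $U=\sum_{i=1}^L\varepsilon_i\Phi_{\theta_i}$ with $\varepsilon_i=\pm1$, then $S(U)\le L-1$.

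(b) $S\big(\sum_{i=1}^N(a_i\phi_{\theta_i}+b_i\phi_{\theta_i}')\big)\le2N-1$ for all real $a_i,b_i$.

(c) If $f=\sum_{i=1}^Nc_i\phi_{\theta_i}\ne0$, then $S(f)\le2N-2$. If equality holds, all real zeros of $f$ are simple.

The inequality in (c), and the idea of adding one component at a time along the heat flow, are from [KMV]. For (a) we count crossings of all integer levels at once.

*Proof.* (a) Put $K(g)=\sum_{\ell\in\mathbb Z}S(g-\ell)$. Then $K$ also satisfies (S1) and (S2). We prove $K(U)\le L-1$ by induction. For $L=1$, $U$ takes no integer value.

Let $L\ge2$. By (S1) we may assume $v_1>\dots>v_L$. The function $V=\sum_{i<L}\varepsilon_i\Phi_{(\mu_i,v_i-v_L)}$ is analytic and nonconstant. By (S1) again, we may assume $V(\mu_L)\notin\mathbb Z$.

Let $V_1=V+\varepsilon_L1_{[\mu_L,\infty)}$. Away from $\mu_L$, the functions $V_1$ and $V$ cross integer levels at the same points. At $\mu_L$, $V_1$ jumps across exactly one integer. Hence $K(V_1)=K(V)+1\le L-1$. Since $U=V_1*\phi_{(0,v_L)}$, (S2) completes the induction.

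(b) The function is the pointwise limit of $\epsilon^{-1}\sum_i(\Phi_{\theta_i+\epsilon(-a_i,2b_i)}-\Phi_{\theta_i})$. Apply (a) with $L=2N$, and (S1).

(c) Since $f$ vanishes at $\pm\infty$, we have $S(f')\ge S(f)+1$, so (b) gives the bound. Suppose equality holds and $f$ has a multiple zero. Then $f$ or $f'$ has a zero of even order. Adding a small multiple of $\phi_{\theta_1}$, of suitable sign, to that function creates two more sign changes. This contradicts the bound in (c) or in (b). ∎

**Corollary 5.** Let $\nu$ be a measure on $\mathbb R^2$ with $N\ge1$ atoms.

(a) $\operatorname{ord}\nu\le2N-2$.

(b) The Jacobian of $(m_1,\dots,m_{2N})$ with respect to $(\theta_1,\dots,\theta_N)$ is invertible.

*Proof.* Multiplying by $e^{vt^2/2}$ with $v$ large makes all variances positive and preserves orders of vanishing. So (a) follows from Lemma 4(c) and (S3).

A nonzero kernel vector in (b) gives a nonzero function $\sum_i(a_i+b_it)e^{q_{\theta_i}(t)}=O(t^{2N})$. After the same multiplication, this contradicts Lemma 4(b) and (S3). ∎

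## 3. The inverse inequalities

Now $d$ is arbitrary. Rescaling the data, we assume $\Theta\subset B=\{\theta:\rho(\theta,0)\le1\}$. For entire functions put
$$\|F\|=\sup_{t\in\mathbb C^d}|F(t)|e^{-|t|^2},\qquad \|\nu\|=\|F_\nu\|.$$
For $\theta\in B$ we have $|e^{q_\theta(t)}|\le e^{|t|+|t|^2/2}$. Cauchy's estimates give $|m_\alpha(\nu)|\le C_\alpha\|\nu\|$.

We treat colliding atoms one scale at a time, as Heinrich and Kahn [HK] do for strongly identifiable families.

**Lemma 6.** Let $\nu_n$ be measures with $N\ge1$ atoms $\theta_{n,i}\in B$, each convergent as $n\to\infty$. For each distinct limit $\theta$, let $\nu_n^\theta$ be the part of $\nu_n$ whose atoms tend to $\theta$. Along a subsequence, $\|\nu_n^\theta\|=O(\|\nu_n\|)$ for all $\theta$, and $F_{\nu_n}/\|\nu_n\|$ converges in norm to $\sum_\theta P_\theta e^{q_\theta}$ for some polynomials $P_\theta$.

*Proof.* We induct on $N$ and pass to subsequences freely. The case $N=1$ is clear.

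*Case 1: at least two distinct limits.* Apply the induction hypothesis to each $\nu_n^\theta$, and put $\lambda_n=\max_\theta\|\nu_n^\theta\|$. Then $F_{\nu_n}/\lambda_n\to\sum P_\theta e^{q_\theta}$ with some $P_\theta\ne0$. By linear independence the limit is nonzero. So $\|\nu_n\|/\lambda_n$ has a positive limit, which gives both claims.

*Case 2: a single limit $\theta$.* Let $\tilde\nu_n$ be the zoom at $\theta_{n,1}$ by $s_n=\max_i\rho(\theta_{n,i},\theta_{n,1})\to0$. Case 1 applies to $\tilde\nu_n$. So $\tilde F_n=F_{\tilde\nu_n}/\|\tilde\nu_n\|$ converges to a nonzero function, which vanishes at $0$ to some finite order $j$.

Let $Q_n$ be the Taylor polynomial of $\tilde F_n$ of degree $j$. Let $\lambda_n$ be the largest modulus of a coefficient of $t\mapsto Q_n(s_nt)$. Then $\lambda_n\ge cs_n^j$, and $Q_n(s_nt)/\lambda_n$ tends to a polynomial $P\ne0$. Cauchy's estimates give
$$|\tilde F_n(s_nt)-Q_n(s_nt)|/\lambda_n\le Cs_n|t|^{j+1}e^{s_n^2|t|^2}.$$
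By (1), $F_{\nu_n}/(\lambda_n\|\tilde\nu_n\|)\to Pe^{q_\theta}$ in norm. Normalizing finishes the proof. ∎

Call a measure with $N$ atoms **$r$-admissible** if either $2N-2\le r$, or its weights are integers with $\sum|c_i|\le r$. This property passes to restrictions and zooms.

**Lemma 7.** Let $\nu$ be a measure on $B$ with at most $N$ atoms. The constants below depend only on $N,d,r,\eta$.

(a) If $\nu=\nu'+\nu''$ and the two supports are at distance at least $\eta>0$, then $\|\nu'\|\le C\|\nu\|$.

(b) If all covariances are positive definite, then $\|\nu\|\le C\|p_\nu\|_1$.

(c) If $\nu$ is $r$-admissible, then $\|\nu\|\le C\max_{|\alpha|\le r}|m_\alpha(\nu)|$.

(d) If $\nu$ is $r$-admissible and supported within distance $s\le2$ of $\theta_0\in B$, then its zoom at $\theta_0$ by $s$ satisfies $s^r\|\tilde\nu\|\le C\|\nu\|$.

*Proof.* For (a)–(c), take a sequence $\nu_n$ along which the ratio of the two sides tends to infinity. By Lemma 6 we may assume that the atoms converge and that $F_n=F_{\nu_n}/\|\nu_n\|\to F\ne0$.

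In (a), $\nu_n'$ is a sum of parts $\nu_n^\theta$, so Lemma 6 gives a contradiction. In (b), $|F_{\nu_n}(i\xi)|\le\|p_{\nu_n}\|_1$ for real $\xi$. So $F$ vanishes on $i\mathbb R^d$, a contradiction.

In (c), $F$ vanishes at $0$ to order greater than $r$. Choose a real unit vector $y$ with $t\mapsto F(ty)$ not identically zero. Let $f_n$ and $f$ be the functions on $\mathbb R$ with Fourier transforms $F_n(i\xi y)e^{-2\xi^2}$ and $F(i\xi y)e^{-2\xi^2}$. Then $f_n\to f$ uniformly, and $f$ is a nonzero Schwartz function whose moments of orders $0,\dots,r$ vanish. Also, $\|\nu_n\|f_n$ is the combination of the densities $\phi_{(y^\top\mu_{n,i},\,y^\top\Sigma_{n,i}y+4)}$ with the weights of $\nu_n$.

We may assume that all $\nu_n$ are admissible for the same reason. For the first reason, Lemma 4(c) and (S1) give $S(f)\le r$, contradicting (S3).

For the second, $m_0(\nu_n)$ is an integer and is $o(\|\nu_n\|)=o(1)$, so it is eventually zero. The Fourier transforms divided by $\xi$ then still converge in $L^1$. Hence $U_n(x)=\int_{-\infty}^xf_n$ converges uniformly to the Schwartz function $U(x)=\int_{-\infty}^xf$. Lemma 4(a) gives $S(U)\le r-1$. But the moments of $U$ of orders $0,\dots,r-1$ vanish, contradicting (S3).

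(d) By (1), $s^{|\alpha|}m_\alpha(\tilde\nu)=\partial^\alpha(e^{-q_{\theta_0}}F_\nu)(0)=O(\|\nu\|)$. Apply (c) to $\tilde\nu$. ∎

**Proposition 8.** Let $G,G'\in\mathcal G_k$, $\nu=G-G'$, $r\ge1$ and $\lambda,\eta>0$. Suppose the support of $\nu$ is partitioned into one or more sets at mutual distance at least $\eta$, and that the restriction of $\lambda\nu$ to each set is $r$-admissible. Then $W_r(G,G')^r\le C\|\nu\|$, where $C=C(k,d,r,\lambda,\eta)$.

*Proof.* First let $\nu$ be any $r$-admissible measure on $B$. Suppose its support is split into sets $A,A'$ at distance at least $\delta$, where $\delta\le2$. We claim that
$$|\nu(A)|\,\delta^r\le C\|\nu\|.\tag{2}$$
We induct on the number $N$ of atoms. If $A$ or $A'$ is empty, use $|m_0(\nu)|\le\|\nu\|$.

Otherwise, zoom at an atom by its largest distance $s$ to another atom. Let $\tilde A$ be the image of $A$, and note that $\delta/s\le2$. The distances from the zoomed atoms to $0$ include $0$ and $1$. So $\tilde\nu=\nu'+\nu''$, where both parts are nonzero and their supports are at distance at least $1/N$. Induction and Lemma 7(a),(d) give
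$$|\nu(A)|(\delta/s)^r\le\big(|\nu'(\tilde A)|+|\nu''(\tilde A)|\big)(\delta/s)^r\le C\|\tilde\nu\|\le Cs^{-r}\|\nu\|.$$
This proves (2). Applying (2) to each set of the partition and using Lemma 7(a), we obtain (2) for the measure in the proposition.

Take a minimum spanning tree of the support of $\nu$. Deleting an edge $e$ of length $\ell_e$ leaves two sets $A_e,A_e'$ at distance $\ell_e$. The flow on the tree from $\nu_+$ to $\nu_-$ carries mass $|\nu(A_e)|$ through $e$. Decompose it into directed paths, and leave the common mass of $G$ and $G'$ in place. Each path has fewer than $2k$ edges, so this coupling gives
$$W_r(G,G')^r\le(2k)^{r-1}\sum_e|\nu(A_e)|\,\ell_e^r\le C\|\nu\|.\qquad∎$$

**Proof of the inequalities in Theorems 1(a) and 2(a).** The measure $\nu=G-G'$ is always $(4k-2)$-admissible. On $\mathcal G_w$ with $D=\operatorname{den}(w)<\infty$, the measure $D\nu$ is $2D$-admissible. So Proposition 8 and Lemma 7(b),(c) give
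$$W_r^r\le C\|\nu\|\le C\Delta_r\le C\|\nu\|\le C\|p_\nu\|_1.$$
On $\mathcal G_w$, an optimal coupling can be taken at a vertex of the polytope of nonnegative $k\times k$ matrices with both marginals $w$. The nonzero entries of these finitely many vertices are bounded below. Hence $W_\infty\le CW_r$. ∎

## 4. The maximum likelihood estimator

Let $h^2(p,p')=\frac12\int(\sqrt p-\sqrt{p'})^2$ and $\hat h=h(p_{\hat G},p_G)$. Recall that $\|p-p'\|_1\le2\sqrt2\,h(p,p')$.

We use a standard consequence of [WS, Theorem 1]. If a class of densities has Hellinger bracketing entropy $O(\log(1/\epsilon))$, then, uniformly over the true density,
$$\mathbb P(\hat h>y)\le Ce^{-cny^2}\qquad\text{for }y\ge C\sqrt{\log n/n}.\tag{3}$$
Our class satisfies this condition. Indeed, the gradient of $p_G(x)$ in its finitely many parameters is bounded, over the convex hull of the parameter set, by a fixed integrable function $E(x)$. So an $\epsilon$-net of parameters yields brackets $[(p-\epsilon E)_+,\,p+\epsilon E]$ of squared Hellinger width $O(\epsilon)$.

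For location mixtures, the logarithm has been removed by local entropy bounds [GvH, HM]. We remove it only when all fitted atoms are near true atoms of substantial weight. In the remaining case the inverse inequality has a better exponent, and (3) suffices.

Put $\Lambda=d\max_\Theta\|\Sigma^{-1}\|_{\rm op}$, $\eta_0=(8e\Lambda)^{-1/2}<1$, and $\psi_{\theta,\alpha}=(-\partial_x)^\alpha\phi_\theta/\sqrt{\Lambda^{|\alpha|}\alpha!}$.

**Lemma 9.** For $\theta\in\Theta$ we have $\int\psi_{\theta,\alpha}^2/\phi_\theta\le1$. Let $\nu$ be a measure on $\Theta$ supported within distance $s\le\eta_0$ of $\theta$, and let $\tilde\nu$ be its zoom at $\theta$ by $s$. Then, pointwise,
$$p_\nu=\sum_{|\alpha|\ge\operatorname{ord}\nu}a_\alpha\psi_{\theta,\alpha},\qquad|a_\alpha|\le\|\tilde\nu\|\Big(\frac s{2\eta_0}\Big)^{|\alpha|}.$$

*Proof.* Apply $\partial_a^\alpha\partial_b^\alpha$ at $a=b=0$ to
$$\int\frac{\phi_\theta(x-a)\phi_\theta(x-b)}{\phi_\theta(x)}\,dx=e^{a^\top\Sigma^{-1}b}.$$
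This gives $\int(\partial^\alpha\phi_\theta)^2/\phi_\theta\le|\alpha|!\,\|\Sigma^{-1}\|_{\rm op}^{|\alpha|}\le\Lambda^{|\alpha|}\alpha!$.

Cauchy's estimate on the polydisc with radii $\sqrt{\alpha_j/2}$ bounds the coefficient of $t^\alpha$ in $F_{\tilde\nu}$ by $\|\tilde\nu\|(2e)^{|\alpha|/2}/\sqrt{\alpha!}$. Insert this Taylor series in (1) and invert the Fourier transform term by term. This is justified because $\int|\xi^\alpha|e^{-\xi^\top\Sigma\xi/2}d\xi\le C\sqrt{\Lambda^{|\alpha|}\alpha!}$. ∎

Fix $\omega>0$ and put $\eta=\min\{\eta_0,\omega\}$. Given $G,G'\in\mathcal G_k$, join two points of $\operatorname{supp}G\cup\operatorname{supp}G'$ when their distance is at most $\eta/(2k)$. Call the connected components *clusters*. They have diameter less than $\eta$. Call $G'$ *anchored* if every cluster contains an atom of $G$ of weight at least $\omega$.

**Lemma 10.** For all $G\in\mathcal G_k$ and $y>0$,
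$$\mathbb P(\hat G\text{ is anchored and }\hat h>y/\sqrt n)\le C_\omega/y.$$
Consequently, $\mathbb E[\hat h^\kappa;\ \hat G\text{ anchored}]\le C_{\omega,\kappa}\,n^{-\kappa/2}$ for $0<\kappa<1$.

*Proof.* Consider the functions $g=p_{G'}/p_G-1$, where $G'$ is anchored and $h(p_{G'},p_G)\le\delta$. Apply Lemma 9, with $s=\eta$, to the restriction of $G'-G$ to each cluster. By Lemma 7(a),(b),(d),
$$g=\sum_{\theta,\alpha}a_{\theta,\alpha}\,\frac{\psi_{\theta,\alpha}}{p_G},\qquad|a_{\theta,\alpha}|\le C\delta\,2^{-|\alpha|},$$
where $\theta$ ranges over the atoms of $G$ of weight at least $\omega$. Each $\psi_{\theta,\alpha}/p_G$ has norm at most $\omega^{-1/2}$ in $L^2(p_G)$. So, for independent random signs $\epsilon_i$,
$$\mathbb E\sup_g\Big|\frac1n\sum_i\epsilon_ig(X_i)\Big|\le\frac{C\delta}{\sqrt n}.$$

The function $\ell(x)=\log(1+x/2)$ is 1-Lipschitz on $[-1,\infty)$ and vanishes at $0$. Write $P_n$ and $P$ for the empirical and true laws. Symmetrization and the contraction principle [LT, Lemma 6.3 and Theorem 4.12] each cost a factor of 2. Hence
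$$\mathbb E\sup_g|(P_n-P)\ell(g)|\le C\delta/\sqrt n.$$

For the function $\hat g$ associated with $\hat G$, concavity gives $P_n\ell(\hat g)\ge\frac12P_n\log(p_{\hat G}/p_G)\ge0$. With $\bar p=(p_G+p_{\hat G})/2$, we also have
$$-P\ell(\hat g)=\mathrm{KL}(p_G\|\bar p)\ge2h^2(p_G,\bar p)\ge\hat h^2/8.$$
By Markov's inequality, the probability that $\hat G$ is anchored and $\delta/2<\hat h\le\delta$ is at most $C/(\delta\sqrt n)$. Sum over $\delta=2^jy/\sqrt n$, $j\ge1$. ∎

In the next two proofs, $h_0$ is a small constant. The losses are bounded, so by (3) the event $\hat h>h_0$ contributes $O(e^{-cn})$.

**Proof of Theorem 1(b).** Take $\omega=\min_iw_i$. If $\hat h\le h_0$, then $W_\infty(\hat G,G)\le\eta/(2k)$ by part (a), so $\hat G$ is anchored. Use $W_\infty^2\le C\hat h^{2/r}$ and Lemma 10, noting that $r\ge2k\ge4$. ∎

**Proof of Theorem 2(b) and the upper bound in (d).** For the global statement put $k_0=1$. In both cases $r=4(k-k_0)+2$, and there is $\omega>0$ such that every $G$ considered has $k_0$ atoms of weight at least $\omega$ at mutual distance at least $\omega$. These atoms lie in different clusters. If $\hat h\le h_0$, part (a) shows that each of these $k_0$ clusters also contains an atom of $\hat G$.

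Count the atoms of $G$ and of $\hat G$ separately, so there are at most $2k$ in total. Each of the $k_0$ clusters above contains at least two. Hence every cluster contains at most $2(k-k_0)+2$, and $\hat G-G$ is $r$-admissible on every cluster. Proposition 8 and Lemma 7(b) give $W_p^p\le C\hat h^{p/r}$. By Lemma 10, the anchored event contributes $O(n^{-p/(2r)})$.

If $\hat G$ is not anchored, there is an additional cluster. Then every cluster contains at most $2(k-k_0)+1$ atoms, so $W_{r-2}^{r-2}\le C\hat h$. Therefore $W_p^p\le C\hat h^\kappa$ with $\kappa=\min\{1,p/(r-2)\}>p/r$. By (3), this event contributes $O((\log n/n)^{\kappa/2})=O(n^{-p/(2r)})$. ∎

**Remark.** For a fixed $G$ with exactly $k_0<k$ atoms, the total count is $k+k_0$. The same proof then gives the bound in (b) with $r=2(k-k_0+1)$ and a constant depending on $G$. For $p<r$, this removes both the logarithm and the weight floor from the pointwise rate of [HN, ZZ].

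## 5. Proof of Theorem 3

Here $d=1$. Call a measure with $N$ atoms in $\mathbb R^2$ *extremal* if its order is $2N-2$. A translation makes all variances positive, so statement 1 of Theorem 3 says that an extremal measure with weights $c_i$ exists.

We attach a tree to each extremal measure and show that every tree occurs. We then identify the edge weights as heat fluxes and deform them to any prescribed values.

Regard atom $i$ as a heat source at $z_i=(\mu_i,\tau_i)$, where $\tau_i=-v_i$. Put
$$u(x,\tau)=\sum_{i:\,\tau_i<\tau}c_i\,\phi_{(\mu_i,\tau-\tau_i)}(x),\qquad N(\tau)=\#\{i:\tau_i<\tau\}.$$
Away from the sources, $u$ is smooth and satisfies $\partial_\tau u=\frac12\partial_x^2u$.

Call $\nu$ *full at time* $\tau^*>\max\tau_i$ if $S(u(\cdot,\tau^*))=2N-2$. By (S1) and Lemma 4(c), this is an open condition on the weights and atoms. By (S3), an extremal measure is full at every such time.

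### Step 1. The tree of a full measure

Let $\nu$ be full at $\tau^*$. By (S2), $S(u(\cdot,\tau))$ does not increase between source times. At a source time, approximate each new point mass by a narrow rectangle and use (S1) and (S2). This shows that:

* a source adds at most two sign changes;
* it adds none if $c_iu(z_i)>0$;
* $j$ simultaneous earliest sources create at most $j-1$ sign changes.

Fullness therefore forces a unique earliest source, which we call the *root*. In particular, **the largest variance is attained by exactly one atom**. Fullness also forces $S(u(\cdot,\tau))=2N(\tau)-2$ for $\tau_{\rm root}<\tau\le\tau^*$. By Lemma 4(c), these sign changes are the only zeros, and they are simple.

Every other source satisfies $c_iu(z_i)<0$. Otherwise, since zeros are simple, an arbitrarily small change of $\mu_i$ would make $c_iu(z_i)>0$ while preserving fullness.

By the implicit function theorem and the exact count, the zeros move along smooth curves that never meet. Existing curves continue across source times, because they avoid the sources.

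Let $i$ be a non-root source and $\epsilon>0$ small. Just after time $\tau_i$, the function $c_iu$ is positive at $\mu_i$ and negative at $\mu_i\pm\epsilon$. So this source emits two curves $\zeta_i^-(\tau)<\zeta_i^+(\tau)$, both tending to $\mu_i$ as $\tau\downarrow\tau_i$. By the count, there are no other zeros.

Let $R_i$ be the open region between these two curves, and let $R_{\rm root}=\{\tau>\tau_{\rm root}\}$. Any two of these regions are nested or disjoint. Define the parent of a non-root $j$ to be the index of the smallest region containing $z_j$. This defines a tree $T(\nu)$.

Let $\Omega_i$ be the set of points of $R_i$ where $u\ne0$ and which lie in no child's region. At each time, each gap between zeros, including the two unbounded gaps, lies in exactly one $\Omega_i$. After time $\tau_i$, the set $\Omega_i$ contains at least one gap.

On $\Omega_i$, $u$ has the sign of $c_i$. Indeed, this holds just inside $\zeta_i^\pm$, or near $x=\pm\infty$ for the root, and passing over a child's region crosses an even number of zeros. It follows that adjacent vertices of $T(\nu)$ have opposite signs.

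### Step 2. The tree is locally constant

Fix a non-root $i$. Choose a small box centered at $z_i$, first its width and then its height, so that:

* it contains no other source;
* $c_iu<0$ on its two sides $x=\text{const}$;
* $c_iu>0$ on the segment $x=\mu_i$ from just above the source to the top of the box.

This is possible because, near $z_i$, $u$ is $c_i$ times the heat kernel plus a smooth function of the opposite sign. For the same reason, the three properties persist, with the same box, under small changes of $\nu$.

The curves $\zeta_i^\pm$ stay in the box until they reach its top, and they enclose no source there. So on the top edge they are the zeros nearest to $\mu_i$ on each side. These zeros are simple, so they depend continuously on $\nu$. By the implicit function theorem, so do the curves from then until $\tau^*$.

No other source lies in the box or on these curves. Hence the relations $z_j\in R_i$ are locally constant in $\nu$. So are the labelled tree $T(\nu)$ and the left-to-right order of the curves at time $\tau^*$.

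### Step 3. Every tree occurs

A single atom of either sign is extremal. We show that, given an extremal $\nu$ with $N$ atoms, a leaf can be attached to any vertex of $T(\nu)$. By induction, every tree with either of its two alternating sign patterns then comes from some extremal measure.

Put $r=2N-2$, so $m_r(\nu)\ne0$. Define the Hermite polynomials by $e^{xt-t^2/2}=\sum_jH_j(x)t^j/j!$. Let $a$ be the $l$-th smallest zero of $H_{r+1}$, where $1\le l\le r+1$.

For small $s>0$, we seek an extremal measure
$$\nu'+\gamma s^r\delta_{(b/s,\,-1/s^2)},\tag{4}$$
where $\nu'$ has $N$ atoms and its weights and atoms are close to those of $\nu$. The required equations are
$$m_j(\nu')+\gamma s^{r-j}H_j(b)=0\quad(0\le j\le r),\qquad s\,m_{r+1}(\nu')+\gamma H_{r+1}(b)=0.\tag{5}$$
At $s=0$ they are solved by $\nu'=\nu$, $b=a$ and $\gamma=\gamma_0=-m_r(\nu)/H_r(a)\ne0$.

At this point the derivative in $(\nu',\gamma,b)$ is block triangular, with three blocks. The equations with $j<r$ have full rank in $\nu'$: a weight controls $m_0$, and the atoms control the other moments by Corollary 5(b). The other two blocks are $H_r(a)\ne0$ and $\gamma_0H_{r+1}'(a)\ne0$. So the derivative is surjective, and (5) has solutions $(\nu_s,\gamma_s,b_s)\to(\nu,\gamma_0,a)$ as $s\to0$.

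It remains to locate the new source, which appears at time $s^{-2}$. Let $u_s$ be the heat solution of (4), and let $\phi=\phi_{(0,1)}$. Taylor expansion of $\phi_{(s\mu,1+s^2v)}(x)$ in $s$ gives
$$s^{-r-1}u_s(x/s,s^{-2})=\phi(x)\sum_{j\le r}s^{j-r}m_j(\nu_s)\frac{H_j(x)}{j!}+O(s).$$
By (5) and the Christoffel–Darboux formula, this converges to
$$-\gamma_0\,\phi(x)\sum_{j\le r}\frac{H_j(a)H_j(x)}{j!}=\frac{m_r(\nu)}{r!}\,\phi(x)\,\frac{H_{r+1}(x)}{x-a}.$$
So the $r$ zeros of $u_s(\cdot,s^{-2})$, multiplied by $s$, converge to the zeros of $H_{r+1}$ other than $a$. The new source therefore lies in the $l$-th gap.

Fix a time $\tau^*$ later than all sources of $\nu$. By Step 2, for small $s$ the measure $\nu_s$ has the same tree as $\nu$, and the same order of curves at $\tau^*$. By Step 1 applied to (4), this order persists until time $s^{-2}$. Thus the tree of (4) is $T(\nu)$ with a leaf attached to the vertex $i$ whose set $\Omega_i$ contains the $l$-th gap. Every vertex arises for some $l$.

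### Step 4. Fluxes

Let $\nu$ be extremal with $N\ge2$, and put $u_i=|u|1_{\Omega_i}$. For the edge $e$ joining $j$ to its parent, let $\beta_e$ be the positive measure $\frac12|\partial_xu|\,d\tau$ on the two curves $\zeta_j^\pm$. We claim that, for $\chi\equiv1$ and for $\chi\in C_c^\infty(\mathbb R^2)$,
$$\sum_{e\ni i}\int\chi\,d\beta_e=|c_i|\,\chi(z_i)+\iint\big(\partial_\tau\chi+\tfrac12\partial_x^2\chi\big)u_i\,dx\,d\tau.\tag{6}$$

Between source times, integration by parts on the gaps in $\Omega_i$ gives
$$\frac d{d\tau}\int\chi u_i\,dx=\int\big(\partial_\tau\chi+\tfrac12\partial_x^2\chi\big)u_i\,dx-\frac12\sum\chi\,|\partial_xu|,$$
where the sum is over the finite endpoints of those gaps.

Near a source $z_j$, the function $u_j$ differs from $|c_j|$ times the heat kernel by a bounded function, and every other $u_i$ is bounded. So $\int\chi u_i\,dx$ is continuous in $\tau$, except for a jump of $|c_i|\chi(z_i)$ at $\tau_i$. It vanishes before $\tau_i$. It also tends to $0$ as $\tau\to\infty$, because $m_0(\nu)=0$ implies $\|u(\cdot,\tau)\|_1\to0$. Integrating in $\tau$ proves (6), first for $\chi\equiv1$, which shows that each $\beta_e$ is finite, and then in general.

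With $\chi\equiv1$, (6) reads $|c_i|=\sum_{e\ni i}\beta_e(\mathbb R^2)$. This proves that statement 1 implies statement 2.

### Step 5. All edge weights occur

Fix a tree $T$ on $N\ge2$ vertices with alternating signs $\sigma_i$. For $b\in(0,\infty)^{N-1}$ put $c_i(b)=\sigma_i\sum_{e\ni i}b_e$. Let $\mathcal E$ be the set of $b$ for which some extremal measure has weights $c(b)$ and tree $T$.

The map $b\mapsto c(b)$ is injective, as one sees by removing leaves one at a time. So such a measure has $\beta_e(\mathbb R^2)=b_e$. By Steps 3 and 4, $\mathcal E$ is nonempty.

*$\mathcal E$ is open.* The equation $m_0=0$ holds for every $b$. By Corollary 5(b), the equations $m_1=\dots=m_{2N-3}=0$ can be maintained under small changes of $b$ by moving the atoms slightly. By Step 2 the tree does not change.

*$\mathcal E$ is closed in $(0,\infty)^{N-1}$.* Let $b^n\to b$ with $b^n\in\mathcal E$, and let $\nu_n$ be corresponding measures. Zooming preserves extremality and the tree. So we may assume that $\theta_{n,1}=0$, that $\max_i\rho(\theta_{n,i},0)=1$, and that the sources converge to points $z_i$. If the $z_i$ are distinct, then $b\in\mathcal E$ by Step 2.

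Suppose they are not distinct. The limit measure has fewer than $N$ atoms and order at least $2N-2$, so it is zero by Corollary 5(a). Hence the heat solutions tend to zero in $L^1_{\rm loc}(\mathbb R^2)$. Take a test function $0\le\chi\le1$ with $\chi(z_i)=1$. Then (6) gives
$$\sum_{e\ni i}\int\chi\,d\beta_e^n\longrightarrow\sum_{e\ni i}b_e.$$
Each term on the left is at most $b_e^n$. So $\int\chi\,d\beta_e^n\to b_e$ for every $e\ni i$.

If an edge $e=ij$ had $z_i\ne z_j$, two such test functions with disjoint supports would give $2b_e\le b_e$, which is false. Since $T$ is connected, all the $z_i$ coincide. This contradicts the normalization.

By connectedness, $\mathcal E=(0,\infty)^{N-1}$. So statement 2 implies statement 1. ∎

## 6. Lower bounds

For integer weights, the next lemma and its stitching proof come from the theory of Davenport–Zannier polynomials; see [PZ]. Theorem 3 is a heat-equation analogue of the correspondence between those polynomials and weighted trees.

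**Lemma 11.** Let $(a_1,\dots,a_p)$ and $(a_1',\dots,a_q')$ be probability vectors with positive entries. Suppose these entries have no common denominator smaller than $p+q-1$. Then some spanning tree of the complete bipartite graph $K_{p,q}$ has positive edge weights with vertex sums $a_i$ and $a_j'$.

*Proof.* A vertex of the transportation polytope gives a positively weighted forest with the required vertex sums. Choose such a forest with as few components as possible, and suppose it is disconnected.

Suppose edges $(i,j)$ and $(i',j')$ in different components have weights $x<y$. Delete $(i,j)$, lower the weight of $(i',j')$ to $y-x$, and add the edges $(i,j')$ and $(i',j)$ with weight $x$. This preserves the vertex sums and merges two trees into one, a contradiction.

Hence all edges have the same weight $1/M$, where $M\le p+q-2$ is the number of edges. Then $M$ is a common denominator, again a contradiction. ∎

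We now construct probability measures $G^+,G^-$ on $\mathbb R^2$ whose difference is extremal of order $r$.

*Known weights.* Put $M=\min\{\operatorname{den}(w),2k-1\}$ and $q=M+1-k$. Since $\operatorname{den}(w)\ge k$, we have $1\le q\le k$. Apply Lemma 11 to $w$ and $(w_1,\dots,w_{q-1},\,w_q+\dots+w_k)$, and then apply Theorem 3. We obtain $G^+$ and $G^-$ whose difference is extremal with $M+1$ atoms, so its order is $2M=r$. Both have the form $\sum_iw_i\delta_{\theta_i}$, since atoms may coincide.

*Unknown weights.* By Step 3, applied to a path, there is an extremal measure with $k$ positive and $k-1$ negative atoms. Add one more atom as in (4). The relevant Hermite polynomial has $4k-3\ge5$ zeros $a$, and the sign of $\gamma_0$ alternates along them by interlacing. So we can choose $a\ne0$ with $\gamma_0<0$.

For small $s$, the new mean $b_s/s$ differs from all the other means. Normalizing the weights gives $G^+$ and $G^-$ with $k$ atoms each and different $\mu$-marginals. Their difference has order $4k-2=r$.

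In both constructions the variance marginals differ, because the largest variance is attained only once (Step 1).

**Completion of Theorems 1 and 2.** Zoom so that an atom of $G^-$ is at $0$ and all atoms lie in $B$. Fix an interior point $\theta_0$ of $\Theta$. Let $G_s^\pm$ be the images of $G^\pm$ under
$$(\mu,v)\mapsto\theta_0+(s\mu e_1,\ s^2v\,e_1e_1^\top).$$
For small $s$ they belong to the class considered. By (1), their difference has order $r$. This proves the last assertion of Theorem 1(a).

Since $p_{G_s^-}\ge c\,\phi_{\theta_0}$, Lemma 9 gives
$$\int\frac{(p_{G_s^+}-p_{G_s^-})^2}{p_{G_s^-}}\le Cs^{2r}.$$
On the other hand, $W_1(G_s^+,G_s^-)\ge cs$ and $W^{\rm cov}(G_s^+,G_s^-)\ge cs^2$. For unknown weights we also have $W^{\rm loc}(G_s^+,G_s^-)\ge cs$.

Take $s=\epsilon n^{-1/(2r)}$ with $\epsilon$ a small constant. The two laws of the sample are then at total variation distance at most $1/2$. By Le Cam's two-point bound, every estimator has maximal risk at least one quarter of the distance between $G_s^+$ and $G_s^-$, in each of these pseudometrics. This proves Theorems 1(c) and 2(c).

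For Theorem 2(d), use the construction with $k-k_0+1$ in place of $k$. Let $\theta_0$ be an interior atom of $G_0$, and replace this atom by $G_0(\{\theta_0\})\,G_s^\pm$. The distances $W^{\rm loc}$ and $W^{\rm cov}$ depend only on the difference of the two measures, so the same argument applies. ∎

## 7. The two-component model of Manole and Ho

Their model is a subclass of $\mathcal G_w$ with $w=(\pi,1-\pi)$. For $\pi=1/2$, their loss is comparable to $W_\infty$.

For $\pi<1/2$, any coupling of the labels charges $(2,2)$. It also charges either $(1,1)$, or both $(1,2)$ and $(2,1)$. By the triangle inequality, $\max_i\rho(\theta_i,\theta_i')\le3W_\infty$. So their labelled loss is also at most $CW_\infty$.

Theorem 1(b) therefore bounds the risk of their MLE by $Cn^{-1/8}$ for $\pi=1/2$, and by $Cn^{-1/12}$ for every $\pi\in(0,1/2)$. These bounds match their lower bounds up to constants.

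Their conjecture needs only Corollary 5(a), which is the bound of [KMV]. In their notation, with $c=\pi/(1-\pi)$, the asymmetric system of order $r$ says that the coefficients of $t,\dots,t^r$ vanish in $F_\nu$, where
$$\nu=\pi\big(\delta_{(x_1,y_1)}-\delta_0\big)+(1-\pi)\big(\delta_{\theta+(-cx_1,y_2)}-\delta_\theta\big),\qquad\theta=((c+1)x_2,\,y_3).$$
This measure has total mass zero and at most four atoms, so $r=6$ forces $\nu=0$. Since $\pi\ne1/2$, this means $x_1=y_1=y_2=0$. Together with their bound $\bar r\ge6$, this gives $\bar r_{\rm asym}(\pi)=6$ for every $\pi\in(0,1/2)$.
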